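\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\AJ}{AJ}
\newcommand{\aCH}{\widehat{\CH}{}}
\newcommand{\adeg}{\operatorname{\widehat{deg}}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\van}{\mathrm{van}}

\begin{document}
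\title{Heights of Arithmetic Diagonal Cycles for Divisors in Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to a smooth ample divisor $X$ in a $g$-dimensional abelian variety $B$ with good reduction over a number field a primitive, homologically trivial cycle of codimension $g$ on $X\times B$. Its canonical arithmetic self-intersection number is an explicit multiple of the N\'eron--Tate height of $X$. This gives the strict Hodge index inequality of Gillet and Soul\'e for these classes, and an analogue in every dimension of Zhang's formula for the Gross--Schoen cycle. If $B$ is a power of an elliptic curve with complex multiplication, one component of the cycle has no local correction terms outside the supersingular places. Under a condition on the reduction of $X$ at those places, we prove that its Beilinson--Bloch height is non-zero and has the sign conjectured by Beilinson. For every $g\ge2$ the result covers cycles of infinite order in the Griffiths group.
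\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field, $S=\Spec\mathcal O_K$, and $W$ a smooth projective $K$-variety of dimension $2g-1$. Beilinson \cite{Be} and Bloch \cite{Bl1} define a height pairing on homologically trivial cycles of codimension $g$ on $W$ which extend suitably to a model. Beilinson conjectures that
\begin{equation}\label{conj}
(-1)^g\langle z,z\rangle>0
\end{equation}
for every such class $z\neq0$ in $\CH^g(W)_\Q$ which is primitive. Gillet and Soul\'e \cite{GS2} conjecture the same inequality for primitive classes in the arithmetic Chow group of a regular model of $W$.

The simplest example is the class $z=[x]-[0]$ on an elliptic curve. Here $-\langle z,z\rangle$ is twice the N\'eron--Tate height of $x$, and \eqref{conj} holds. The first test in higher codimension is the Gross--Schoen cycle $\Delta$ on the cube of a curve $C$ of genus $r\geq2$ \cite{GrS}. Zhang \cite{Zh3} proved
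\[
\langle\Delta,\Delta\rangle=\frac{2r+1}{2r-2}\,\omega_a^2-\sum_v\varphi(C_v)\log N(v),
\]
using local intersection numbers on $C^2$. Kolb \cite{Ko} extended this local calculus to all powers of $C$, and Amini \cite{Am} proved Kolb's vanishing conjecture. The formula does not decide the sign, because non-negative local terms are subtracted from a positive global term. Partial lower bounds are due to Wilms \cite{Wi} and to Gao and Zhang \cite{GZ}. Gu \cite{Gu} has expressed heights of cycles of any dimension on an abelian variety as intersection numbers of adelic line bundles, with positivity left as a conjecture.

We treat a family of cycles in arbitrary codimension for which the sign can be decided. Let $\cB/S$ be an abelian scheme of relative dimension $g\ge2$ with generic fibre $B$. Let $X\subset B$ be a smooth ample divisor and $L$ a symmetric ample line bundle numerically proportional to $X$. Write $\theta\in\aCH^1(\cB)$ for the canonical arithmetic class of $L$ and $h(X)=(\theta^g\mid\overline X)$ for the N\'eron--Tate height of $X$, where $\overline X$ is the closure in $\cB$. In Section~\ref{s:diag} we construct the \emph{arithmetic diagonal}
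\[
\gamma\in\CH^g(X\times B)_\Q ,
\]
the part of the graph of $X\to B$ which belongs to the primitive middle cohomology of $B$. It comes with a canonical arithmetic extension $\hat\gamma$. Set $c_g=\frac1{g+1}\binom{2g+2}{g}$.

\begin{thm}\label{thmA}
Assume that $\overline X$ is regular. Then $\hat\gamma\in\aCH^g(\overline X\times_S\cB)$ is primitive for an ample hermitian line bundle, and
\[
(-1)^g\adeg(\hat\gamma^2)=\frac{c_g}{(L^g)}\,h(X)>0 .
\]
\end{thm}

To pass to the Beilinson--Bloch height we need a condition on the special fibres.

\begin{defn}\label{mild}
The divisor $X$ has \emph{mild reduction} at a finite place $v$ if the geometric fibre $\overline X_{\bar v}$ has smooth and ample strict transform in the blow-up of $\cB_{\bar v}$ at some finite set of points. The set may be empty.
\end{defn}

\begin{thm}\label{thmB}
If $X$ has mild reduction at all finite places, then
\[
(-1)^g\langle\gamma,\gamma\rangle=\frac{c_g}{(L^g)}\,h(X)-\sum_{\sigma:K\to\C}\varphi(X_\sigma),
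\]
where the numbers $\varphi(X_\sigma)>0$ are the invariants of Definition~\ref{phi}.
\end{thm}

This formula has the same shape as Zhang's, and the same difficulty with signs. Our main result removes the local terms. Let $B=E^g$, where $E$ has complex multiplication over $K$. Then $H^{g,0}(B)\oplus H^{0,g}(B)$ is the complexification of a rational Hodge structure $T$. Let $\delta$ be the corresponding component of $\gamma$.

\begin{thm}\label{thmC}
Let $X\subset E^g$ be a smooth ample divisor with mild reduction at the supersingular places of $E$. Then
\[
(-1)^g\langle\delta,\delta\rangle=\frac{2}{(L^g)}\,h(X)>0 .
\]
In particular $\delta\ne0$, and Beilinson's inequality \eqref{conj} holds for $\delta$.
\end{thm}

Nothing is assumed at the ordinary places, and $h(X)$ need not be large. Theorem~\ref{general} treats generically finite morphisms $X\to E^g$. There the height can vanish, and we show that it does so only if the cycle is zero in the rational Chow group. The next result shows that Theorem~\ref{thmC} reaches beyond algebraically trivial cycles, whose heights come from points on abelian varieties.

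\begin{thm}\label{thmD}
Let $g\ge2$ and let $L$ be the $n$-th power, $n\geq3$, of a symmetric ample line bundle on $E^g$. There is a Zariski dense set of divisors $X\in|L|(\overline K)$ to which Theorem~\ref{thmC} applies and for which no non-zero multiple of $\delta$ is algebraically equivalent to zero.
\end{thm}

Several ingredients come from earlier work. Zhang \cite{Zh4} introduced arithmetic diagonals for a curve in a surface. The Lefschetz decomposition of the motive of an abelian scheme and its arithmetic version are due to K\"unnemann \cite{Ku1,Ku2}; we derive the identities we need directly. Bloch \cite{Bl2} used the Hodge structure $T$ for $g=3$ to study the Ceresa cycle of the Fermat quartic. The strict inequalities rest on Zhang's proof of the Bogomolov conjecture \cite{Zh2}.

These results fall short of the Hodge index conjecture itself. They concern particular cycles, and they do not give the sign of the Gross--Schoen height. We also do not prove that the right-hand side of Theorem~\ref{thmB} is non-negative, as \eqref{conj} predicts. Conventions and quoted results are collected in Appendix~\ref{app}.

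\section{The Arithmetic Diagonal}\label{s:diag}

We first derive some relations in the arithmetic Chow ring. They determine the self-intersection of the diagonal without any moving of cycles.

\subsection{Canonical Classes}
Extend $L$ to a rigidified line bundle on $\cB$ and give it the cubical metric \cite{MB1}. Its first arithmetic Chern class is $\theta$. For an arithmetic variety $\cW$ and $S$-morphisms $s,t:\cW\to\cB$ set
\[
\theta(s)=s^*\theta,\qquad \theta(s,t)=\tfrac12\bigl(\theta(s+t)-\theta(s)-\theta(t)\bigr).
\]
By the isometric theorem of the cube, $\theta(s,t)$ is symmetric and biadditive, and $\theta(s,s)=\theta(s)$. The curvature of $\theta$ is translation invariant.

\begin{lem}\label{nil}
We have $\theta^{g+1}=0$ in $\aCH^{g+1}(\cB)$. This also holds for $g=1$.
\end{lem}
\begin{proof}
Zero-cycles of degree zero on a closed fibre of $\cB$ are torsion, and $\Pic(S)$ is finite. Using the zero section we get $\CH^{g+1}(\cB)=0$. Hence $\theta^{g+1}=a(\eta)$ for a form $\eta$ of top degree. The map $[2]^*$ acts on such classes by $2^{2g}$, but it acts on $\theta^{g+1}$ by $2^{2g+2}$.
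\end{proof}

Pulling back along $ms+nt$ for all integers $m,n$ shows that every coefficient of the polynomial
\begin{equation}\label{poly}
\bigl(m^2\theta(s)+2mn\,\theta(s,t)+n^2\theta(t)\bigr)^{g+1}
\end{equation}
vanishes. In particular
\begin{equation}\label{top}
\theta(s)^{g+1}=0,\qquad\theta(s)^g\,\theta(s,t)=0 .
\end{equation}

\begin{defn}
We set
\[
\Pi(s,t)=\sum_{0\le 2j\le g}\frac{\bigl(\theta(s)\theta(t)\bigr)^j\bigl(-2\theta(s,t)\bigr)^{g-2j}}{j!\,(j+1)!\,(g-2j)!}\in\aCH^g(\cW).
\]
\end{defn}

\begin{prop}\label{Pi}
The following relations hold:
\begin{enumerate}[(i)]
\item $\theta(s)\Pi(s,t)=\theta(t)\Pi(s,t)=0$.
\item $\Pi(s,t)\equiv\theta(t-s)^g/g!$ modulo the ideal $(\theta(s),\theta(t))$.
\item $\Pi(s,t)^2=(-1)^gc_g\,\theta(s)^g\theta(t)^g/(g!)^2$.
\end{enumerate}
\end{prop}
\begin{proof}
Replace $t$ by $-t$ in \eqref{poly}. The coefficient of $m^{g+2}n^g$ is then $(g+1)!\,\theta(s)\Pi(s,t)$. Together with symmetry this gives (i). Both sides of (ii) are congruent to $(-2\theta(s,t))^g/g!$.

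Put $u=t-s$. By (i) and (ii) we have $\Pi(s,t)^2=\Pi(s,t)\theta(u)^g/g!$. By \eqref{top}, the class $\theta(u)^g$ annihilates $\theta(u)$ and $\theta(s,u)$. We may therefore replace $\theta(t)$ and $\theta(s,t)$ by $\theta(s)$ in the first factor. This factor becomes $c\,\theta(s)^g$, where $(g+1)!\,c$ is the coefficient of $m^{g+2}n^g$ in $(m-n)^{2g+2}$. Thus $c=(-1)^gc_g/g!$. Finally $\theta(s)^g\theta(u)^g=\theta(s)^g\theta(t)^g$, again by \eqref{top}.
\end{proof}

Let $\chi=(L^g)/g!$ and let $s,t$ be the two projections of $\cB\times_S\cB$. On every geometric fibre the cohomology class of $\pi=\chi^{-1}\Pi(s,t)$ has K\"unneth type $(g,g)$. By (i) it lies in $P^g\otimes P^g$, where $P^g$ is the primitive middle cohomology. The diagonal has class $\theta(t-s)^g/(L^g)$. Hence (ii) identifies the class of $\pi$ with the component of the diagonal in $P^g\otimes P^g$.

\subsection{The Self-Intersection Number}
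\begin{defn}
Let $\cX$ be an arithmetic variety of relative dimension $g-1$ and $f:\cX\to\cB$ an $S$-morphism. Regard $f$ and the second projection $t$ as morphisms on $\cW=\cX\times_S\cB$. We set
\[
\hat\gamma_f=\chi^{-1}\Pi(f,t)\in\aCH^g(\cW),\qquad h(f)=\adeg\bigl((f^*\theta)^g\bigr),
\]
where the degree is taken on $\cX$. For a smooth divisor $X\subset B$, the \emph{arithmetic diagonal} $\gamma$ is the restriction of $\pi$ to $X\times B$.
\end{defn}

The push-forward of $\theta(t)^g$ along the smooth morphism $\cW\to\cX$ is the integer $(L^g)=g!\chi$. Proposition~\ref{Pi}(iii) and the projection formula give
\begin{equation}\label{square}
(-1)^g\adeg(\hat\gamma_f^2)=\frac{c_g}{(L^g)}\,h(f).
\end{equation}

We use the following consequence of weak Lefschetz both at the archimedean and at the finite places.

\begin{lem}\label{lef}
Let $Y$ be a smooth ample divisor in a smooth projective variety $M$ of dimension $g$ over an algebraically closed field. If $\Omega\in H^g(M)$ satisfies $\Omega\cup[Y]=0$, then $\Omega|_Y=0$.
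\end{lem}
\begin{proof}
The Gysin map $H^g(Y)\to H^{g+2}(M)(1)$ is dual to the isomorphism $H^{g-2}(M)\to H^{g-2}(Y)$. It sends $\Omega|_Y$ to $\Omega\cup[Y]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $f$ be the inclusion of $\overline X$ and $\hat\gamma=\hat\gamma_f$. The formula is \eqref{square}. An ample divisor is not a translate of an abelian subvariety, so $h(X)>0$ by Theorem~\ref{bog}.

For a constant $c>0$ consider $H=\theta(f)+\theta(t)+a(c)$. This class is relatively ample and has positive curvature. By Theorem~\ref{bog} it gives positive height to every horizontal subvariety. It is therefore ample \cite{Zh1}. By Proposition~\ref{Pi}(i) we have $H\hat\gamma=a(c\,\omega(\hat\gamma))$. Since $[X]$ is proportional to $c_1(L)$, Lemma~\ref{lef} shows that $P^g$ restricts to zero on $X$. Thus $\gamma$ is homologically trivial, the form $\omega(\hat\gamma)$ is exact, and $H\hat\gamma=0$.
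\end{proof}

\section{Local Contributions}

The Beilinson--Bloch height is computed with a flat extension of $\gamma$ (see Appendix~\ref{app}). We now measure how far $\hat\gamma$ is from being flat.

\subsection{Finite Places}
\begin{ex}
Smooth reduction is mild. More generally, suppose that $L$ is relatively very ample and $X\equiv nL$. Suppose that the only singularities of $\overline X_{\bar v}$ are $k<n/2$ double points whose projectivized tangent cones are smooth. Blow them up, with exceptional divisors $D_i$. The strict transform is smooth and has class $nL-2\sum D_i$. This class is ample, because $kL-\sum D_i$ is nef and $L-\varepsilon\sum D_i$ is ample for small $\varepsilon>0$. So the reduction is mild.
\end{ex}

\begin{lem}\label{finite}
Let $X$ have mild reduction at $v$, and let $f:\cX\to\cB$ factor through $\overline X$. Let $z\in\aCH^g(\cB\times_S\cB)$ be a polynomial in divisor classes. Assume that its $\ell$-adic class on the geometric fibre at $v$ is $\sum\Omega_i\otimes\Omega_i'$, with $\Omega_i\in H^g(\cB_{\bar v})$ and $\Omega_i\cup[\overline X_{\bar v}]=0$. Then
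\[
\bigl((f\times1)^*z\mid V\bigr)=0
\]
for every $g$-dimensional cycle $V$ in the fibre of $\cX\times_S\cB$ at $v$.
\end{lem}
\begin{proof}
By the projection formula it suffices to show that $z$ has degree zero on each $g$-dimensional subvariety $V$ of $\overline X_{\bar v}\times\cB_{\bar v}$. Let $b:M\to\cB_{\bar v}$ be the blow-up from Definition~\ref{mild} and $Y\subset M$ the strict transform. The classes $b^*\Omega_i$ restrict to zero on the exceptional divisors. Hence $b^*\Omega_i\cup[Y]=0$, and $b^*\Omega_i|_Y=0$ by Lemma~\ref{lef}. So $z$ is homologically trivial on $Y\times\cB_{\bar v}$. As $Y\to\overline X_{\bar v}$ is surjective, a positive multiple of $V$ is the push-forward of a cycle on $Y\times\cB_{\bar v}$. The claim follows.
\end{proof}

\subsection{Archimedean Places}
Fix $\sigma:K\to\C$. Give $W_\sigma=X_\sigma\times B_\sigma$ the K\"ahler form $\Theta$ which is the curvature of $\theta(s)+\theta(t)$. Let $\omega_\sigma$ be the restriction to $W_\sigma$ of the curvature of $\pi$. It is an exact real $(g,g)$-form with $\Theta\wedge\omega_\sigma=0$.

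\begin{defn}\label{phi}
Choose a real $(g-1,g-1)$-form $\eta_\sigma$ with $dd^c\eta_\sigma=\omega_\sigma$ and set
\[
\varphi(X_\sigma)=\frac{(-1)^g}2\int_{W_\sigma}\eta_\sigma\wedge\omega_\sigma .
\]
By Stokes' theorem this does not depend on the choice of $\eta_\sigma$.
\end{defn}

\begin{lem}\label{phipos}
We have $\varphi(X_\sigma)>0$.
\end{lem}
\begin{proof}
Let $G$ be the Green operator, $\Lambda$ the adjoint of multiplication by $\Theta$, and $u=G\omega_\sigma$. Then $u$ is closed and $\Theta\wedge u=0$. Its degree is $\dim_\C W_\sigma+1$, so $u=\Theta\wedge\Lambda u$. By the K\"ahler identities, $\omega_\sigma=dd^*u$ is a real multiple of $dd^c\Lambda u$. We may thus take $\eta=\eta_\sigma$ to be a multiple of $\Lambda u$. Then $\Theta\wedge\partial\eta=0$, so $\partial\eta$ is a primitive form of type $(g,g-1)$. By Stokes' theorem,
\[
\varphi(X_\sigma)=\frac{(-1)^{g-1}i}{4\pi}\int_{W_\sigma}\partial\eta\wedge\overline{\partial\eta}.
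\]
The pointwise Hodge--Riemann relations show that this is positive unless $\partial\eta=0$, which would force $\omega_\sigma=0$. Choose unitary linear coordinates on $B_\sigma$ in which a tangent space of $X_\sigma$ is $dz_g=0$. The primitive form
\[
(dz_1\wedge d\bar z_1-dz_g\wedge d\bar z_g)\wedge dz_2\wedge\dots\wedge dz_{g-1}
\]
does not vanish on this space. Since the curvature of $\pi$ is a non-degenerate tensor in the invariant primitive forms, $\omega_\sigma\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $f:\cX\to\overline X$ be a regular alteration of degree $m$. Then $h(f)=m\,h(X)$. Let $\eta$ be the pull-back of the forms $\eta_\sigma$, chosen compatibly with complex conjugation. The class $\hat\gamma_f-a(\eta)$ has curvature zero, and by Lemma~\ref{finite} it is flat. Therefore
\[
m\langle\gamma,\gamma\rangle=\adeg\bigl((\hat\gamma_f-a(\eta))\,\hat\gamma_f\bigr)
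=\adeg(\hat\gamma_f^2)-(-1)^g\,m\sum_\sigma\varphi(X_\sigma).
\]
Now apply \eqref{square} and Lemma~\ref{phipos}.
\end{proof}

\section{Complex Multiplication}\label{s:cm}

From now on $\cE/S$ is an elliptic curve with generic fibre $E$, and $F=\End_K(E)\otimes\Q$ is an imaginary quadratic field. Every CM elliptic curve has such a model after a finite extension of $K$. We fix embeddings of $F$ into $\C$ and $\overline\Q_\ell$ and put $\cB=\cE^g$.

\subsection{The Determinant Component}
Let $\vartheta\in\aCH^1(\cE)$ be the canonical symmetric class of degree one. It satisfies $\vartheta(bs)=b\bar b\,\vartheta(s)$ for $b\in\End(E)$. Choose $\tau\in\End(E)$ with $\bar\tau=-\tau\ne0$. For $s,t:\cW\to\cE$ set
\[
Q(s,t)=\vartheta(s,t)+\tau^{-1}\vartheta(\tau s,t)\in\aCH^1(\cW)\otimes_\Q F .
\]
This is the hermitian form associated with $\vartheta$. It is $\End(E)$-linear in $s$, and it satisfies $Q(t,s)=\overline{Q(s,t)}$ and $Q(s,s)=\vartheta(s)$. The bar acts on the coefficients in $F$.

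\begin{lem}\label{Q}
For all $s,t,t':\cW\to\cE$ we have
\[
Q(s,t)Q(s,t')=0,\qquad Q(s,t)\overline{Q(s,t)}=-\vartheta(s)\vartheta(t).
\]
\end{lem}
\begin{proof}
By Lemma~\ref{nil} the class
\[
\vartheta(bs+t)=b\bar b\,\vartheta(s)+b\,Q(s,t)+\bar b\,\overline{Q(s,t)}+\vartheta(t)
\]
has square zero for every $b\in\End(E)$. The functions $b^i\bar b^j$ on $\End(E)$ are linearly independent. The coefficient of $b\bar b$ gives the second relation. The coefficient of $b^2$ gives $Q(s,t)^2=0$, and polarization in $t$ gives the first.
\end{proof}

\begin{defn}
Let $f=(f_1,\dots,f_g):\cX\to\cE^g$, with $\cX$ an arithmetic variety of relative dimension $g-1$. Let $t_1,\dots,t_g$ be the coordinates of the second factor of $\cW=\cX\times_S\cE^g$. We set
\[
\kappa_f=\prod_{i=1}^gQ(f_i,t_i),\qquad
\hat\delta_f=(-1)^g(\kappa_f+\overline{\kappa_f})\in\aCH^g(\cW).
\]
The class on the generic fibre is denoted by $\delta_f$. For a smooth divisor $X\subset E^g$ the same formula defines $\delta\in\CH^g(X\times E^g)$.
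\end{defn}

By Lemma~\ref{Q}, the class $\kappa_f$ is multilinear and alternating in the $f_i$. It is annihilated by all $Q(f_i,f_j)$ and $Q(t_i,t_j)$. Every symmetric class on $E^g$ is an $F$-linear combination of such classes. Hence
\begin{equation}\label{prim}
\theta(f)\,\hat\delta_f=\theta(t)\,\hat\delta_f=0
\end{equation}
for every symmetric $L$. These relations hold already on $\cE^g\times_S\cE^g$. Lemma~\ref{Q} also gives
\[
\hat\delta_f^2=2(-1)^g\prod_i\vartheta(f_i)\vartheta(t_i).
\]
Write $\theta(f)=\sum m_{ij}Q(f_i,f_j)$ with a hermitian matrix $(m_{ij})$. The alternating property yields $\theta(f)^g=g!\det(m_{ij})\prod\vartheta(f_i)=(L^g)\prod\vartheta(f_i)$. Therefore
\begin{equation}\label{dsquare}
(-1)^g\adeg(\hat\delta_f^2)=\frac2{(L^g)}\,h(f).
\end{equation}

\subsection{Vanishing of the Local Terms}
On $E\times E$ the class $Q(s,t)$ is an eigenvector of $(\tau\times1)^*$ with eigenvalue $\tau$. Its curvature and its $\ell$-adic classes therefore have the form $s^*\alpha\wedge t^*\alpha'$, where $\alpha$ has degree one and is an eigenvector for $F$. Put $\Omega=\alpha_1\wedge\dots\wedge\alpha_g$, where $\alpha_i$ is the pull-back of $\alpha$ from the $i$-th factor of $E^g$. In each realization, $\kappa_f$ is then a multiple of $f^*\Omega$. The same holds for $\overline{\kappa_f}$ with the other eigenvector.

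\begin{prop}\label{flat}
The class $\hat\delta_f$ has curvature zero. It has degree zero on all $g$-dimensional cycles in the fibre at a finite place $v$ in each of the following cases:
\begin{enumerate}[(i)]
\item $E$ is ordinary at $v$;
\item $\cX$ is smooth above $v$;
\item $f$ factors through the closure of a smooth ample divisor with mild reduction at $v$.
\end{enumerate}
\end{prop}
\begin{proof}
At an archimedean place, $\alpha$ is a multiple of $dz$ or of $d\bar z$. So $\Omega$ has type $(g,0)$ or $(0,g)$. Its pull-back to a manifold of dimension $g-1$ vanishes identically. This proves the first assertion. In particular $\delta_f$ is homologically trivial, and (ii) follows from smooth proper base change. Case (iii) follows from Lemma~\ref{finite} and \eqref{prim}.

In case (i), let $q=N(v)$ and let $\phi\in F$ be the Frobenius endomorphism of $\cE_v$. The geometric Frobenius acts on $\Omega$ by $\phi^g$ or $\bar\phi^g$. Since $\cE_v$ is ordinary, each of these numbers is a unit at one prime of $F$ dividing $q$. On the other hand, $\cX_v$ is proper of dimension $g-1$. By Theorem~\ref{deligne}, every Frobenius eigenvalue on $H^g(\cX_{\bar v},\overline\Q_\ell)$ is divisible by $q$. Hence $f^*\Omega=0$, and $\hat\delta_f$ is homologically trivial on the fibre at $v$.
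\end{proof}

\begin{thm}\label{general}
Assume that $f:\cX\to\cE^g$ satisfies (ii) or (iii) of Proposition~\ref{flat} at every supersingular place. Then $\hat\delta_f$ is flat and
\[
(-1)^g\langle\delta_f,\delta_f\rangle=\frac2{(L^g)}\,h(f)\ge0 .
\]
If $\cX_K$ is geometrically connected and $f_K$ is generically finite onto its image, the following are equivalent:
\begin{enumerate}[(a)]
\item $\langle\delta_f,\delta_f\rangle=0$;
\item $f_1,\dots,f_g$ are linearly dependent over $\End(E)$;
\item $\delta_f=0$ in $\CH^g(\cX_K\times E^g)$.
\end{enumerate}
\end{thm}
\begin{proof}
The first part follows from Proposition~\ref{flat}, equation \eqref{dsquare} and Theorem~\ref{bog}. If (a) holds, then Theorem~\ref{bog} shows that the image of $f_K$ is a torsion translate of an abelian subvariety of codimension one. It lies in the kernel of a non-zero homomorphism $E^g\to E$, which gives (b). Since $\kappa_f$ is multilinear and alternating, (b) implies (c). Clearly (c) implies (a).
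\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Apply the first part of Theorem~\ref{general} to a regular alteration of $\overline X$ and divide by its degree. As before, $h(X)>0$ because $X$ is ample.
\end{proof}

Theorem~\ref{general} also gives definiteness on whole subspaces of the Chow group.

\begin{cor}
Let $\cX$ have geometrically connected generic fibre and be smooth above the supersingular places. Let $(f_1,\dots,f_{g-1}):\cX\to\cE^{g-1}$ be dominant. Then $s\mapsto\delta_{(f_1,\dots,f_{g-1},s)}$ induces an injective $\Q$-linear map
\[
\bigl(\cE(\cX)\otimes\Q\bigr)\big/\bigl(Ff_1+\dots+Ff_{g-1}\bigr)\longrightarrow\CH^g(\cX_K\times E^g),
\]
and $(-1)^g\langle\cdot,\cdot\rangle$ is positive definite on its image.
\end{cor}
\begin{proof}
The class $\kappa_f$ is additive in its last argument. Each morphism $(f_1,\dots,f_{g-1},s)$ is generically finite onto its image, so Theorem~\ref{general} applies.
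\end{proof}

\begin{rem}
Some condition at the supersingular places is needed for the formula. Let $X$ be a hyperelliptic curve of genus at least two, and let $f_1,f_2:X\to E$ be independent morphisms vanishing at a Weierstrass point. Then $h(f)>0$, but $\delta_f=0$. Indeed, $\delta_f$ is invariant under the hyperelliptic involution, so it descends to
\[
\CH^2(\mathbb P^1\times E^2)=\CH^2(E^2)\oplus\CH^1(E^2).
\]
The first component vanishes by restriction to the Weierstrass point. The second vanishes because the characters $b_1b_2$ and $\bar b_1\bar b_2$ of the diagonal endomorphisms do not occur in $\CH^1(E^2)\otimes F$ in characteristic zero.
\end{rem}

\section{Algebraic Equivalence}

Let $L$ be as in Theorem~\ref{thmD}, let $X\in|L|$ be smooth, and put $W=X\times E^g$. Fix an embedding $\overline K\to\C$. Denote by $H_\van$ the kernel of the Gysin map $H^{g-1}(X,\Q)\to H^{g+1}(E^g,\Q)$. Let $N\subset H^{2g-1}(W,\Q)$ be the sum of the images of $H^1$ of curves under algebraic correspondences over $\overline K$. It is a sub-Hodge structure with types $(g,g-1)$ and $(g-1,g)$. We consider the condition
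\begin{equation}\label{G}
N\cap(H_\van\otimes T)=0 .
\end{equation}

\begin{prop}\label{griff}
If $X$ satisfies \eqref{G} and has mild reduction at the supersingular places, then no non-zero multiple of $\delta$ is algebraically equivalent to zero.
\end{prop}
\begin{proof}
For a rational Hodge structure $H$ of odd weight write $J(H)=H_{\mathbb R}/H$ for its intermediate Jacobian modulo torsion. This is an exact functor.

The space $T_\C$ is the sum of the eigenspaces in $H^*(E^g,\C)$ for the characters $\prod b_i$ and $\prod\bar b_i$ of the diagonal endomorphisms. These are also the characters by which they act on $\overline{\kappa}$ and $\kappa$. So a rational combination of diagonal endomorphisms fixes $\delta$ and projects $H^{2g-1}(W)$ onto $H^{g-1}(X)\otimes T$. By \eqref{prim}, the push-forward of $\delta$ to $E^g\times E^g$ is zero. Hence the Abel--Jacobi class $\AJ(\delta)$ lies in $J(H_\van\otimes T)$.

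Suppose that $\delta$ is algebraically trivial. After enlarging $K$ we can write $\delta=\Gamma_*e$. Here $C$ is a smooth projective geometrically connected curve, $e$ is a divisor of degree zero on $C$, and $\Gamma$ is a rational combination of subvarieties of $C\times W$ which are flat over $C$. Then $\AJ(\delta)\in J(N)$, so $\AJ(\delta)=0$ by \eqref{G}. It follows that $\Gamma^*\delta=0$ in $\Pic(C)_\Q$.

Pull everything back to a regular alteration $f:\cX\to\overline X$, choosing again a representative of $\Gamma$ flat over $C$. Since $\hat\delta_f$ is flat, the number $(\hat\delta_f\mid\overline Z)$ depends only on the rational equivalence class of a cycle $Z$ on the generic fibre. For $x\in C(\overline K)$ lying over the closed point $c$, set
\[
\lambda(x)=\frac{(\hat\delta_f\mid\overline{\Gamma_*c})}{[K(c):K]} .
\]
The additive extension of $\lambda$ vanishes on principal divisors, because their norms to $C$ are principal. So $\lambda$ defines a homomorphism $\Pic(C_{\overline K})\to\mathbb R$.

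The class $\hat\delta_f$ is a polynomial in hermitian line bundles. By the Deligne pairing \cite[Chapter 4]{YZ}, the function $\lambda$ is a Weil height for $\Gamma^*\delta=0$, and so it is bounded on $C(\overline K)$. Every class of degree zero is a difference of two effective divisors whose degree is the genus of $C$. Thus $\lambda$ is bounded on $\Pic^0(C_{\overline K})$, hence zero there. We get $\adeg(\hat\delta_f^2)=\lambda(e)=0$, which contradicts Theorem~\ref{thmC}.
\end{proof}

\begin{lem}\label{irr}
If the Galois representation $H_\van\otimes\overline\Q_\ell$ of a field of definition of $X$ is irreducible, then \eqref{G} holds.
\end{lem}
\begin{proof}
The field $F$ acts on $T$ through the first factor of $E^g$. The space $N'=N\cap(H_\van\otimes T)$ is stable under this action, and its $\ell$-adic realization is Galois stable. The two $F$-eigenspaces of $H_\van\otimes T\otimes\overline\Q_\ell$ are irreducible. So $N'\ne0$ would imply $N'=H_\van\otimes T$. By adjunction, $\dim H^{g-1,0}_\van=h^0(L)-1>0$. Hence $H_\van\otimes T$ has a component of type $(2g-1,0)$, which $N$ does not have.
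\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
The bundle $L$ is very ample on all fibres of $\cE^g$. Let $U$ be the open subscheme of the relative linear system which parametrizes smooth divisors. By Bertini's theorem, $U\to S$ is surjective.

The monodromy representation of $U(\C)$ on $H_\van$ is absolutely irreducible, by Lefschetz' theory of vanishing cycles \cite[\S5]{De2}. By Burnside's theorem it remains so modulo a sufficiently large prime $\ell$. Let $G$ be its image modulo $\ell$. After enlarging $K$, the local system modulo $\ell$ defines an \'etale $G$-cover of $U[1/\ell]$ with geometrically connected generic fibre.

By the Lang--Weil estimates we can choose, for each conjugacy class of $G$, a finite place $w\nmid\ell$ and a point of $U(k(w))$ whose Frobenius lies in this class. We take these places distinct. Let $\Omega_w\subset U(\mathcal O_{K_w})$ be the residue disc of the chosen point. We remove from $\Omega_w$ any given proper closed subset of $U_K$; it stays open and non-empty.

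Theorem~\ref{skolem} gives a finite extension $K'/K$ and a point of $U(\mathcal O_{K'})$ such that every $w$ splits completely in $K'$ and the corresponding local points lie in $\Omega_w$. Let $X$ be the associated divisor. It has smooth reduction everywhere and avoids the given closed subset. The image of $\mathrm{Gal}(\overline K/K')$ in $G$ meets every conjugacy class, so it equals $G$. Hence $H_\van\otimes\overline\Q_\ell$ is irreducible. Lemma~\ref{irr} and Proposition~\ref{griff} finish the proof.
\end{proof}

\appendix
\section{Arithmetic Intersection Theory}\label{app}

All Chow groups have rational coefficients, and degrees are not divided by $[K:\Q]$. An \emph{arithmetic variety} is a regular integral scheme, flat and projective over $S$. We use the arithmetic Chow rings of \cite{GS1}, with curvature map $\omega$ and $dd^c=\frac i{2\pi}\partial\bar\partial$. A form $\eta$, taken modulo the images of $\partial$ and $\bar\partial$, defines a class $a(\eta)$. We have
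\[
\omega(a(\eta))=dd^c\eta,\qquad a(\eta)\,x=a(\eta\wedge\omega(x)),\qquad\adeg a(\eta)=\tfrac12\textstyle\int\eta ,
\]
the last for $\eta$ of top degree. For $x\in\aCH^p(\cW)$ and a cycle $Z$ of dimension $p$, the number $(x\mid Z)$ is the height of \cite{BGS}. If $Z$ lies in the fibre at $v$, it equals $\deg(x\cap Z)\log N(v)$.

Let $\cW$ have relative dimension $2g-1$. A class $\hat z\in\aCH^g(\cW)$ is \emph{flat} if $\omega(\hat z)=0$ and $(\hat z\mid V)=0$ for all vertical cycles $V$ of dimension $g$. In that case $\adeg(\hat z\hat w)$ depends only on the restriction of $\hat w$ to $\CH^g(\cW_K)$. If $z$ and $w$ have flat extensions $\hat z$ and $\hat w$, their \emph{Beilinson--Bloch pairing} is $\langle z,w\rangle=\adeg(\hat z\hat w)$. When no regular model is given, one pulls back to a regular alteration \cite[Theorem 8.2]{dJ} and divides by its degree; compare \cite[\S1]{Ku3}. Our formulas show that the values computed here do not depend on the alteration of $\overline X$.

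We use the following three theorems.

\begin{thm}[Zhang \cite{Zh1,Zh2}]\label{bog}
The N\'eron--Tate height of a subvariety of an abelian variety over $K$, with respect to a symmetric ample line bundle, is non-negative. It is zero if and only if the geometric components of the subvariety are translates of abelian subvarieties by torsion points.
\end{thm}

\begin{thm}[{Deligne \cite[5.5.3]{De1}}]\label{deligne}
Let $Y$ be a proper scheme of dimension at most $d$ over $\mathbb F_q$, and let $i>d$. Every eigenvalue of the geometric Frobenius on $H^i(Y_{\overline{\mathbb F}_q},\overline\Q_\ell)$ is $q^{i-d}$ times an algebraic integer.
\end{thm}

\begin{thm}[{Moret-Bailly \cite[Th\'eor\`eme 1.3]{MB2}}]\label{skolem}
Let $U\to S$ be smooth, quasi-projective and surjective, with geometrically irreducible generic fibre. For finitely many finite places $w$ let $\Omega_w\subset U(\mathcal O_{K_w})$ be open and non-empty. Then there are a finite extension $K'/K$ in which these places split completely and a point of $U(\mathcal O_{K'})$ which lies in $\Omega_w$ under every $K$-embedding $K'\to K_w$.
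\end{thm}

\end{document}
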